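\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathcal D}
\newcommand{\Sv}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}

\title[Gehring's exponent]{Gehring's exponent for gradient maps and for small distortion in three dimensions}
\author{Claude}
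\date{Autonomous unpublished manuscript}

\subjclass[2020]{30C65, 35J60, 49J45}
\keywords{Quasiconformal mappings, higher integrability, Morse index, Hessian equations, Ahlfors operator}

\begin{document}

\begin{abstract}
Gehring conjectured in 1973 that the derivatives of a $K$-quasiconformal map in $\R^n$ are locally $p$-integrable whenever
\[
 p<\frac{n}{1-K^{-1/(n-1)}}.
\]
We prove this, with the weak-type endpoint, for gradients of convex functions, in every dimension and for every $K$. In dimension three we settle the infinitesimal form of the conjecture without any gradient assumption. It follows that the optimal exponent $p(3,K)$ for arbitrary $K$-quasiconformal maps has the predicted behavior
\[
 \lim_{K\downarrow1}p(3,K)\log K=6.
\]
For arbitrary maps and fixed $K$ the conjecture remains open. The proofs adapt the continuum-in-opening method of Nascimento and Teixeira. At each opening we count local minima against saddles of index one, and we estimate the resulting Jacobians only after all openings have been integrated.
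\end{abstract}

\maketitle

\section{Introduction}

\subsection{The optimal exponent problem}

Let $F\in W^{1,n}_{\rm loc}$ be a sense-preserving homeomorphism between domains of $\R^n$, and let $\lambda_1\ge\dots\ge\lambda_n$ be the singular values of $DF$. The outer and inner dilatations $K_O(F)$ and $K_I(F)$ are the least constants for which
\begin{equation}\label{eq:dilatations}
 \lambda_1^n\le K_O\det DF,\qquad \det DF\le K_I\lambda_n^n
 \qquad\text{a.e.}
\end{equation}
The map is $K$-quasiconformal if both are at most $K$. For $K>1$, let $p(n,K)$ be the supremum of the exponents $p$ such that every $K$-quasiconformal map belongs to $W^{1,p}_{\rm loc}$.

Bojarski \cite{Bojarski} in the plane, and Gehring \cite{Gehring} in all dimensions, proved that $p(n,K)>n$. The radial stretching
\begin{equation}\label{eq:radial}
 x\longmapsto|x|^{\alpha-1}x,\qquad \alpha=K^{-1/(n-1)},
\end{equation}
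has $K_I=K$ and $K_O=1/\alpha\le K$. It shows that
\begin{equation}\label{eq:upper}
 p(n,K)\le p_*(n,K):=\frac{n}{1-K^{-1/(n-1)}},
\end{equation}
and Gehring conjectured that equality holds. For $n=2$ this is Astala's theorem \cite{Astala}; see \cite{Tyson} for a recent survey. For $n\ge3$, Reshetnyak \cite{Res76} showed that $p(n,K)\ge c_n/(K-1)$ when $K$ is close to $1$, which is the correct order.

Much of the later work concerns the outer dilatation alone, for which the natural exponent is $nK_O/(K_O-1)$; see \cite{IM,Iwaniec}. That question is tied to the Beurling--Ahlfors transform, whose norm in the plane was recently computed in \cite{Agazzi}. For $n\ge3$, however, an estimate in terms of $K_O$ cannot reach \eqref{eq:upper}. The map $|x|^{1/K-1}x$ has $K_O=K$ and critical exponent $nK/(K-1)$, which falls short of $p_*(n,K)$ by a factor tending to $n-1$ as $K\downarrow1$. To our knowledge, there was no $n\ge3$ for which either the conjecture for gradient maps or the limit of $p(n,K)\log K$ was known.

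\subsection{Beyond the contact set}

Nascimento and Teixeira \cite{NT} found the sharp $W^{2,\eps}$ exponent for planar supersolutions as follows. They apply the area formula to paraboloids of each opening, keep track of the negative index of the Hessian in the Jacobian, and optimize only after integrating in the opening. The exponent is then read off from the sign of a one-dimensional integral. We follow this scheme, with a different inequality at each opening.

A touching paraboloid records a global minimum of $u(x)-\frac t2|x|^2-y\cdot x$. We count instead all its local minima and all its saddles of index one. Morse theory compares the two numbers, and integration in $t$ produces the kernel
\begin{equation}\label{eq:kernel-intro}
 \int_0^{m_{n-1}}t^{p-n-1}\det(M-tI)\dd t,
\end{equation}
where $m_{n-1}$ is the second smallest eigenvalue of $M=D^2u$. This kernel is nonnegative on the matrices of inner dilatation at most $K$ exactly when $p\le p_*(n,K)$.

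Determinants restricted to a fixed index were introduced by \v Sver\'ak \cite{Sverak}. The closest precedent for our use of Morse theory is Guerra's proof \cite{Guerra} that the Burkholder function is quasiconvex on symmetric $2\times2$ matrices. In the plane, the passage from a one-parameter family of inequalities to an $L^p$ inequality also appears in \cite{BMS}.

\subsection{Gradient maps and a sharp three-dimensional limit}

The first result proves the conjecture for gradients of convex functions, that is, for optimal transport maps of bounded distortion. This class was studied in \cite{KM}.

\begin{theorem}[Gradient maps]\label{thm:gradient}
Let $n\ge2$ and $K>1$. Suppose that $F=\nabla u$ is quasiconformal in $\Omega\subset\R^n$, that $u$ is locally convex, and that $K_I(F)\le K$. Then, for every ball $B\Subset\Omega$,
\[
 \sup_{T>0}\,T^{p_*(n,K)}\,\bigl|\{x\in B:|DF(x)|>T\}\bigr|<\infty.
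\]
In particular, $F\in W^{1,p}_{\rm loc}$ for every $p<p_*(n,K)$.
\end{theorem}

The map \eqref{eq:radial} is the gradient of a convex function, so the exponent is optimal. The second result makes no structural assumption on the map.

\begin{theorem}[Small distortion in dimension three]\label{thm:limit}
Gehring's conjecture in $\R^3$ holds to leading order at $K=1$:
\[
 \lim_{K\downarrow1}\frac{p(3,K)}{p_*(3,K)}=1,
 \qquad\text{equivalently,}\qquad
 \lim_{K\downarrow1}p(3,K)\log K=6.
\]
\end{theorem}

We do not prove the equality $p(n,K)=p_*(n,K)$ for any fixed $K>1$ and $n\ge3$.

\subsection{The infinitesimal estimate}

For a vector field $v$ in three dimensions, put
\[
 g:=\tfrac13\dv v,\qquad \Sv v:=\tfrac12(Dv+Dv^T)-gI.
\]
Here $\Sv$ is the Ahlfors operator. Throughout, $|\cdot|$ denotes the operator norm of a matrix, and $\T^n=\R^n/\Z^n$ has unit volume, with $\Z$ the integers. To first order in $\eps$, the map $\id+\frac\eps3v$ has Jacobian $e^{\eps g}$, and it is $e^\eps$-quasiconformal when $|\Sv v|\le1$. The infinitesimal form of Gehring's conjecture is therefore the following statement.

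\begin{theorem}[Vector fields]\label{thm:fields}
Let $v\in W^{1,1}(\T^3;\R^3)$ satisfy $|\Sv v|\le1$ a.e. Then
\[
 |\{g>\lambda\}|\le6e^{-2\lambda}\qquad\text{for every }\lambda\in\R.
\]
\end{theorem}

The rate $2$ is optimal. The field $v=-\frac32x\log(2|x|)$ on $B_{1/2}$, extended by zero, has $|\Sv v|\le1$ and $g=-\frac32\log(2|x|)-\frac12$ in that ball.

Since $v$ need not be a gradient, the index count cannot be applied to it. We apply it to an auxiliary potential, which solves an obstacle problem for the $2$-Hessian operator, and we test $Dv$ against the cofactor matrix of that potential.

Theorem~\ref{thm:fields} also gives the conjectured exponent, for every $K$, for maps generated by flows; see Proposition~\ref{prop:flows}.

\subsection{Organization of the paper}

Section~\ref{sec:index} contains the inequality at a single opening. In Section~\ref{sec:gradient} we integrate it and prove Theorem~\ref{thm:gradient}. Theorem~\ref{thm:fields} is proved in Section~\ref{sec:fields}, and Theorem~\ref{thm:limit} is deduced from it in Section~\ref{sec:maps}. Section~\ref{sec:consequences} treats flows and indicates the limits of the method.

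\section{Counting critical points by index}\label{sec:index}

The eigenvalues of a symmetric matrix are written $m_1\ge\dots\ge m_n$, and $\sigma_k$ is their $k$-th elementary symmetric function. We set $A:B=\tr(A^TB)$. If $u\in W^{2,n}(\T^n)$, $a\in\R$ and $H=aI+D^2u$, we have the standard identities
\begin{equation}\label{eq:null}
 \int_{\T^n}\sigma_k(H)\dd x=\sigma_k(aI),\qquad \dv\cof H=0.
\end{equation}

For $n\ge2$, define
\[
 \D(H):=\begin{cases}\det H,&m_{n-1}(H)>0,\\0,&m_{n-1}(H)\le0.\end{cases}
\]
On nonsingular matrices, $\D$ equals $|\det H|$ at index zero, $-|\det H|$ at index one, and $0$ at higher index. It is continuous, and $|\D(H)|\le|H|^n$.

\begin{proposition}[Index inequality]\label{prop:index}
For every $u\in W^{2,n}(\T^n)$ and $a\in\R$,
\[
 \int_{\T^n}\D(aI+D^2u)\dd x\le(a_+)^n.
\]
\end{proposition}

\begin{proof}
The left side is continuous in $(u,a)\in W^{2,n}\times\R$. We may thus assume that $u$ is smooth and $a\ne0$. For $y\in\R^n$, consider the function on $\R^n$
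\[
 f_y(x):=u(x)+\frac a2|x|^2-y\cdot x.
\]
Its critical points solve $ax+\nabla u(x)=y$, so they lie in a bounded set. By Sard's theorem, for almost every $y$ they are nondegenerate, hence finite in number. Let $N_k(y)$ be the number of those of index $k$.

The function $\operatorname{sgn}(a)f_y$ is proper and bounded below on the contractible space $\R^n$. If it has $c_k$ critical points of index $k$, the Morse inequalities \cite[\S5]{Milnor} say that
\[
 \sum_{k=0}^nc_kz^k=1+(1+z)\sum_{k=0}^{n-1}d_kz^k
 \qquad\text{with }d_k\ge0.
\]
When $a>0$ we have $N_k=c_k$, and so $N_0-N_1=1-d_1\le1$. When $a<0$ we have $N_k=c_{n-k}$, and so $N_0-N_1=-d_{n-2}\le0$.

The map $x\mapsto ax+\nabla u(x)$ descends to a map from $\T^n$ to the torus $a\T^n$ of side $|a|$. The preimages of the class of $y$ correspond bijectively to the critical points of $f_y$. The area formula, applied separately to the points of index zero and of index one, gives
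\[
 \int_{\T^n}\D(aI+D^2u)\dd x=\int_{a\T^n}(N_0-N_1)\dd y\le(a_+)^n.\qedhere
\]
\end{proof}

\section{Integration in the opening}\label{sec:gradient}

\subsection{The kernel}

For $p>n$, put $q:=p-n$ and
\[
 U_p(M,T):=\int_0^Tt^{q-1}\D(M-tI)\dd t,\qquad U_p(M):=U_p(M,\infty).
\]
The integrand is nonnegative for $t<m_n$ and nonpositive for $t>m_n$. Hence $T\mapsto U_p(M,T)$ first increases and then decreases, and
\begin{equation}\label{eq:truncation}
 U_p(M,T)\ge\min\{0,U_p(M)\}
\end{equation}
for every symmetric $M$ and every $T>0$. Explicitly,
\begin{equation}\label{eq:explicit}
 U_p(M)=\sum_{k=0}^n\frac{(-1)^k}{q+k}\,\sigma_{n-k}(M)\,(m_{n-1})_+^{q+k}.
\end{equation}
Let $\mathcal C_K$ consist of the zero matrix and the positive definite matrices with $\det M\le Km_n^n$. On this closed cone, $|M|\le Km_n$.

\begin{lemma}[Sign of the kernel]\label{lem:sign}
If $M\in\mathcal C_K$ and $n<p\le p_*(n,K)$, then
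\[
 U_p(M)\ge c_{n,p}\Bigl(1-\frac qpK^{1/(n-1)}\Bigr)m_n^p,
 \qquad c_{n,p}:=\int_0^1t^{q-1}(1-t)^{n-1}\dd t.
\]
The factor in parentheses is positive for $p<p_*$ and vanishes at $p=p_*$.
\end{lemma}

\begin{proof}
We may assume $M\ne0$. Put
\[
 s:=(m_1\cdots m_{n-1})^{1/(n-1)},\qquad
 \rho(t):=t^{q-1}\prod_{i<n}(m_i-t).
\]
All integrals below are over $(0,m_{n-1})$, where $\rho>0$. The hypothesis reads $s\le K^{1/(n-1)}m_n$, and $U_p(M)=\int(m_n-t)\rho\dd t$.

The function $t(s-t)\rho(t)$ vanishes at both endpoints. Its derivative is
\[
 \rho(t)\Bigl[q(s-t)-t-\sum_{i<n}\frac{t(s-t)}{m_i-t}\Bigr]
 =\rho(t)\Bigl[qs-pt-t\sum_{i<n}\Bigl(\frac s{m_i}-1\Bigr)\frac{m_i}{m_i-t}\Bigr].
\]
For fixed $t$, both $s/m_i-1$ and $m_i/(m_i-t)$ are decreasing functions of $m_i$. Moreover, $\sum_{i<n}s/m_i\ge n-1$ by the arithmetic--geometric mean inequality. Chebyshev's sum inequality therefore shows that the last sum is nonnegative. Integrating, we find
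\[
 \int t\rho\dd t\le\frac qp\,s\int\rho\dd t\le\frac qpK^{1/(n-1)}m_n\int\rho\dd t.
\]
Finally, $\int\rho\dd t\ge\int_0^{m_n}t^{q-1}(m_n-t)^{n-1}\dd t=c_{n,p}m_n^{p-1}$.
\end{proof}

\subsection{The tail estimate}

\begin{proof}[Proof of Theorem~\ref{thm:gradient}]
We have $u\in W^{2,n}_{\rm loc}$ and $D^2u\in\mathcal C_K$ a.e. Choose $\eta\in C_c^\infty(\Omega)$ with $0\le\eta\le1$ and $\eta=1$ on $B$, and set $w=\eta u$. After a dilation, $w$ is supported in an open unit cube and can be regarded as a function on $\T^n$.

Apply Proposition~\ref{prop:index} with $a=-t$, multiply by $t^{q-1}$, and integrate over $0<t<T$. Since $|\D(M-tI)|\le(2|M|)^n$ for $t>0$, Fubini's theorem applies and gives
\begin{equation}\label{eq:global}
 \int_{\T^n}U_p(D^2w,T)\dd x\le0.
\end{equation}

Write $D^2w=N+E$, where $N=\eta D^2u\in\mathcal C_K$. The matrix $E$ is bounded, because $u$ and $\nabla u$ are locally bounded. By \eqref{eq:explicit}, $U_p$ is continuous, homogeneous of degree $p$, and Lipschitz near each positive definite matrix. Consequently,
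\begin{equation}\label{eq:cutoff}
 U_p(N+E)\ge U_p(N)-C(1+|N|^{p-1}).
\end{equation}

On $B$ we have $D^2w=D^2u$. There $U_p(D^2u,T)\ge0$ for $p\le p_*$, by \eqref{eq:truncation} and Lemma~\ref{lem:sign}. At points of $B$ with $|D^2u|\ge2KT$ we have $m_n\ge2T$, and hence $U_p(D^2u,T)\ge T^p/q$. Outside $B$ we use \eqref{eq:truncation} and \eqref{eq:cutoff}. Thus \eqref{eq:global} yields
\begin{equation}\label{eq:tail}
 \frac{T^p}{q}\bigl|B\cap\{|D^2u|\ge2KT\}\bigr|
 \le\int_{\T^n}\bigl(C(1+|N|^{p-1})-U_p(N)\bigr)_+\dd x.
\end{equation}

If $p<p_*$, then $U_p(N)\ge c|N|^p$, so the integrand on the right is bounded. This proves that $D^2u\in L^r_{\rm loc}$ for every $r<p_*$. In particular, $|N|^{p_*-1}$ is integrable. Since $U_{p_*}(N)\ge0$, the right side of \eqref{eq:tail} is also finite for $p=p_*$.
\end{proof}

\section{Vector fields in dimension three}\label{sec:fields}

In this section $n=3$, and $\Gamma:=\{M=M^T:\sigma_1(M)>0,\ \sigma_2(M)>0\}$. For $M\in\Gamma$ the matrix $(\tr M)I-M$ is positive definite. Thus $m_2+m_3>0$, and in particular $m_2>0$.

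\subsection{A logarithmic kernel}

We need the kernel \eqref{eq:kernel-intro} at $p=2$, where it diverges at $t=0$. We therefore use the following primitive of $t^{-2}\det(M-tI)$:
\[
 \Theta(M,t):=-\frac{\sigma_3(M)}t-\sigma_2(M)\log t+\sigma_1(M)t-\frac{t^2}2.
\]
For $M\in\Gamma$, set $W(M):=\frac32\Theta(M,m_2)$. Then $W(I)=\frac94$.

\begin{lemma}[Mean value of the kernel]\label{lem:mean}
If $u\in C^{1,1}(\T^3)$ and $M=I+D^2u$ lies a.e.\ in a compact subset of $\Gamma$, then $\int_{\T^3}W(M)\dd x\le\frac94$.
\end{lemma}

\begin{proof}
We have
\[
 \Theta(M,m_2)-\Theta(M,1)
 =\int_0^\infty t^{-2}\bigl[\D(M-tI)-\mathbf 1_{\{t<1\}}\det(M-tI)\bigr]\dd t.
\]
The bracket vanishes for $t$ outside a fixed compact subset of $(0,\infty)$. For each $t$, its integral over $\T^3$ is nonpositive, by \eqref{eq:null} and Proposition~\ref{prop:index} with $a=1-t$. Also $\int\Theta(M,1)\dd x=\Theta(I,1)=\frac32$ by \eqref{eq:null}.
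\end{proof}

\begin{lemma}[Pointwise bound]\label{lem:pointwise}
Let $M\in\Gamma$ and $\sigma=\sigma_2(M)$. For every symmetric $Y$ with $\tr Y=0$ and $|Y|\le1$,
\[
 \cof M:Y+W(M)\ge\tfrac54\sigma-\tfrac34\sigma\log\sigma.
\]
\end{lemma}

\begin{proof}
Replacing $M$ by $\lambda M$ multiplies the difference of the two sides by $\lambda^2$. We may therefore assume that the eigenvalues of $M$ are $1+a$, $1$, $m$, with $a\ge0$ and $m\le1$. Then
\[
 \sigma=1+a+2m+am,\qquad W(M)=\tfrac94+\tfrac32a(1-m).
\]
The eigenvalues of $\cof M$ are $1+a$, $(1+a)m$ and $m$. Since $\tr Y=0$, we may subtract the middle one from $\cof M$. This bounds $|\cof M:Y|$ by the difference of the extreme ones, which is $1+a-m+am_-$, where $m_-=\max\{-m,0\}$.

Let $\phi(\sigma):=\sigma\log\sigma-\sigma+1\ge0$. The difference of the two sides is at least
\[
 \tfrac94+\tfrac32a(1-m)-(1+a-m+am_-)-\tfrac12\sigma-\tfrac34+\tfrac34\phi(\sigma)
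 =\tfrac34\phi(\sigma)-2am-am_-.
\]
This is nonnegative when $m\le0$.

Suppose that $0<m\le1$. Then $\frac13a\ge\frac13am$ and $\frac23a+2m\ge\frac4{\sqrt3}\sqrt{am}$. Hence
\[
 \sigma\ge\Bigl(1+\tfrac2{\sqrt3}\sqrt{am}\Bigr)^2.
\]
For $r\ge1$ one has $\phi(r^2)\ge2(r-1)^2$, since the two sides agree at $r=1$ and their derivatives satisfy $4r\log r\ge4(r-1)$. It follows that $\frac34\phi(\sigma)\ge2am$.
\end{proof}

\subsection{The auxiliary obstacle problem}

\begin{lemma}[Test potentials]\label{lem:obstacle}
Let $h\in C^\infty(\T^3)$ be positive, with $\int h\le3$. There is $u\in C^{1,1}(\T^3)$ such that $M=I+D^2u$ lies a.e.\ in a compact subset of $\Gamma$ and, at almost every point,
\[
 \text{either}\quad\sigma_2(M)=h,\qquad\text{or}\quad M=I\ \text{and}\ h\le3.
\]
If $\int h=3$, the first alternative can be arranged everywhere.
\end{lemma}

\begin{proof}
Suppose first that $\int h=3$. Dinew and Ko\l odziej \cite{DK} proved that, on a compact K\"ahler manifold, the complex Hessian equation with a smooth, positive, correctly normalized right side has a smooth admissible solution, unique up to a constant. Apply this on the flat complex torus $\T^3\times i\T^3$, with $h$ depending only on the real variables. By uniqueness, so does the solution. This gives a smooth $u$ with $M\in\Gamma$ and $\sigma_2(M)=h$.

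Now let $\int h<3$ and $f=\sqrt h$. The quadratic form $\sigma_2$ is Lorentzian, and $\Gamma$ is its forward cone. Let $\mathcal A$ be the set of positive definite matrices $\frac12((\tr N)I-N)$ with $N\in\Gamma$ and $\sigma_2(N)=1$. By the reverse Cauchy--Schwarz inequality, for $c>0$,
\begin{equation}\label{eq:bellman}
 M\in\Gamma\ \text{and}\ \sigma_2(M)\ge c^2
 \quad\Longleftrightarrow\quad
 A:M\ge c\ \text{ for all }A\in\mathcal A.
\end{equation}
Let $\mathcal V$ be the set of continuous $\psi\le0$ on $\T^3$ such that $A:(I+D^2\psi)\ge f$ in distributions for every $A\in\mathcal A$. This set is closed under maxima and uniform limits. The first case, applied to $3h/\int h$, provides $\psi_0\in\mathcal V$ and $c_0>0$ with $A:(I+D^2\psi_0)\ge f+c_0$ for all $A\in\mathcal A$. Put $u:=\sup_{\psi\in\mathcal V}\psi$, so that $\psi_0\le u\le0$.

We obtain regularity by the translation argument of Bedford and Taylor \cite{BT}. Write $\psi_z(x)=\frac12(\psi(x+z)+\psi(x-z))$. We have $f_z\ge f-C|z|^2$. Thus, for small $z$ and $\theta=C|z|^2/c_0$, the function $(1-\theta)\psi_z+\theta\psi_0$ lies in $\mathcal V$ whenever $\psi$ does. Since $\mathcal V$ is closed under maxima, it follows that $(1-\theta)u_z+\theta\psi_0\le u$. Hence
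\[
 u_z-u\le\theta\|\psi_0\|_\infty=C'|z|^2.
\]
The bounded function $u$ is therefore semiconcave, and in particular continuous. By compactness it is a uniform limit of elements of $\mathcal V$, so $u\in\mathcal V$. Taking for $A$ the multiple of $I$ in $\mathcal A$ gives $\Delta u\ge-3$. Together with semiconcavity, this shows that $u\in C^{1,1}$. By \eqref{eq:bellman}, $M\in\Gamma$ and $\sigma_2(M)\ge h$ a.e., so $M$ stays in a compact subset of $\Gamma$.

Almost everywhere on $\{u=0\}$ we have $M=I$, and thus $h\le3$. Let $x_0\in\{u<0\}$ be a point of twice differentiability at which $M\in\Gamma$ and $\sigma_2(M)>h$. Let $P$ be the second-order Taylor polynomial of $u$ at $x_0$. If $\eta$ and then $r$ are chosen small, the polynomial
\[
 P_1:=P+\eta\bigl(\tfrac12r^2-|x-x_0|^2\bigr)
\]
is negative in $B_r(x_0)$, satisfies there the inequalities defining $\mathcal V$, and lies below $u$ near $\partial B_r(x_0)$. Replacing $u$ by $\max\{u,P_1\}$ in this ball gives an element of $\mathcal V$ that exceeds $u$ at $x_0$. This is impossible. Hence $\sigma_2(M)=h$ a.e.\ on $\{u<0\}$.
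\end{proof}

\subsection{The level inequality}

\begin{proposition}[Inequality at each level]\label{prop:level}
Let $v\in C^\infty(\T^3;\R^3)$ satisfy $|\Sv v|\le1$, and put $\varphi(z):=e^{4z/3}-1-4z$. Then
\begin{equation}\label{eq:first-moment}
 \int_{\T^3}e^{\frac43(g+\frac12)}\dd x\le3,
\end{equation}
and, for every $s\ge-\frac12$,
\begin{equation}\label{eq:level}
 \int_{\{g>s\}}\varphi(g-s)\dd x\le0.
\end{equation}
\end{proposition}

\begin{proof}
Let $s_0$ be defined by $\int e^{\frac43(g-s_0)}\dd x=3$. For $s\ge s_0$, set $z=g-s$ and $h=e^{4z/3}$, and take $M$ from Lemma~\ref{lem:obstacle}. Define
\[
 \mathcal N:=(\cof M-I):\bigl(Dv-(s+\tfrac12)I\bigr)+W(M)-\tfrac94.
\]
The first term has integral zero by \eqref{eq:null}. Thus $\int\mathcal N\dd x\le0$ by Lemma~\ref{lem:mean}.

Since $\cof M$ is symmetric and has trace $\sigma_2(M)$,
\[
 \mathcal N=\cof M:\Sv v+W(M)+(\sigma_2(M)-3)(z-\tfrac12)-\tfrac94.
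\]
Where $\sigma_2(M)=h$, Lemma~\ref{lem:pointwise} gives
\begin{equation}\label{eq:N}
 \mathcal N\ge\tfrac54h-hz+(h-3)(z-\tfrac12)-\tfrac94=\tfrac34\varphi(z).
\end{equation}
For $s=s_0$ this holds everywhere. Since $\int g\dd x=0$, we get
\[
 0\ge\int_{\T^3}\varphi(g-s_0)\dd x=2+4s_0.
\]
Hence $s_0\le-\frac12$, which is \eqref{eq:first-moment}.

Now let $s\ge-\frac12$. We claim that $\mathcal N\ge\frac34\varphi(z)\mathbf 1_{\{z>0\}}$ a.e. Where $\sigma_2(M)=h$, this follows from \eqref{eq:N}, because $\varphi\ge0$ on $(-\infty,0]$. At the remaining points $M=I$, so $\mathcal N=0$, and $z\le\frac34\log3$. The convex function $\varphi$ is nonpositive on $[0,\frac34\log3]$, since $\varphi(0)=0$ and $\varphi(\frac34\log3)=2-3\log3<0$. This proves the claim, and \eqref{eq:level} follows by integration.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fields}]
Mollification preserves the bound $|\Sv v|\le1$. By Fatou's lemma, we may assume that $v$ is smooth. Put
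\[
 \chi(z):=e^{4z/3}-1-\tfrac43z,\qquad
 E(s):=e^{2s}\int_{\{g>s\}}\chi(g-s)\dd x.
\]
We have $\chi\ge0$, $\chi(0)=\chi'(0)=0$ and $2\chi-\chi'=\frac23\varphi$. By \eqref{eq:level}, $E'(s)\le0$ for $s\ge-\frac12$. By \eqref{eq:first-moment}, $E(-\frac12)\le3/e$. For $\lambda\ge\frac12$, therefore,
\[
 \chi(1)\,|\{g>\lambda\}|\le e^{-2(\lambda-1)}E(\lambda-1)\le3e\cdot e^{-2\lambda}.
\]
Since $\chi(1)>1.46$, we have $3e/\chi(1)<6$. For $\lambda<\frac12$ the assertion is trivial.
\end{proof}

\subsection{Localization}

We use Reshetnyak's Korn inequality for $\Sv$, combined with the Sobolev embedding; see \cite{Res70} and \cite[Chapter~3]{ResBook}. If $v\in W^{1,1}(B_r)$ and $|\Sv v|\le1$, there is a polynomial field $P$ of degree at most two such that
\begin{equation}\label{eq:korn}
 \Sv P=0,\qquad\|v-P\|_{L^\infty(B_r)}\le Cr.
\end{equation}

\begin{lemma}[Local estimate]\label{lem:local}
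Let $v\in W^{1,1}(B_1;\R^3)$ satisfy $|\Sv v|\le1$ and $\|Dv\|_{L^1(B_1)}\le C_1$. For $0<\gamma<2$,
\[
 \int_{B_{1/2}}e^{\gamma g}\dd x\le C(\gamma,C_1).
\]
\end{lemma}

\begin{proof}
A single cutoff would spoil the constant $1$, so we average many. Fix $x_0\in\overline B_{1/2}$ and an integer $J$, and let $B^j=B_{2^{-j}}(x_0)$. For $2\le j\le J+1$, let $P_j$ be given by \eqref{eq:korn} on $B^j$. Choose $\eta_j\in C_c^\infty(B^j)$ with $0\le\eta_j\le1$, $\eta_j=1$ on $B^{j+1}$ and $|\nabla\eta_j|\le C2^j$. Set
\[
 w:=\frac1J\sum_{j=2}^{J+1}\eta_j(v-P_j).
\]
The gradients $\nabla\eta_j$ are nonzero on disjoint sets, so $|\Sv w|\le1+C/J$. Choose $J$ so that $\gamma(1+C/J)<2$.

The field $w$ is supported in a ball of radius $\frac14$ and can be regarded as periodic. Theorem~\ref{thm:fields} bounds the integral of $\exp(\frac\gamma3\dv w)$. On $B^{J+2}$, the field $v-w$ is the mean of the $P_j$. By \eqref{eq:korn}, Poincar\'e's inequality and the equivalence of norms on quadratic polynomials, $|DP_j|\le C(J,C_1)$ there. This proves the estimate on $B^{J+2}$, and a finite covering completes the proof.
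\end{proof}

\section{From vector fields to mappings}\label{sec:maps}

Throughout this section, $F$ is $e^\eps$-quasiconformal in $\Omega\subset\R^3$ and $\eps>0$ is small. Constants $C$ are numerical unless a dependence is indicated.

\subsection{Approximation by similarities}

We recall Reshetnyak's stability theorem; see \cite{Res76}, \cite[Chapter~4]{ResBook}, and the recent account \cite{Zhang}. There are $\Lambda>1$ and $\eps_0>0$ with the following property. If $B_\Lambda\subset\Omega$ and $\eps\le\eps_0$, then $F=\Psi\circ G$ on $B_1$, where $\Psi$ is a sense-preserving M\"obius transformation and
\begin{equation}\label{eq:stability}
 \|G-\id\|_{W^{1,4}(B_1)}\le C\eps.
\end{equation}
On small balls, $\Psi$ can be replaced by a similarity. To state this, put
\[
 \omega(x,r):=\inf\Bigl\{\Bigl(\fint_{B_r(x)}|R^{-1}DF-I|^4\Bigr)^{1/4}:R\in\R_+SO(3)\Bigr\}.
\]

\begin{lemma}[Small scales]\label{lem:similarity}
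For all sufficiently small $\eps$ there is $r_0(\eps)>0$ such that
\begin{equation}\label{eq:omega}
 \omega(x,r)\le C\eps
\end{equation}
whenever $r\le r_0\min\{1,\dist(x,\partial\Omega)\}$.
\end{lemma}

\begin{proof}
Suppose that $B_\Lambda\subset\Omega$. By \eqref{eq:stability}, $|G-\id|\le C\eps$ on $B_1$, and so $G(B_1)\supset B_{3/4}$. The pole $y_0$ of $\Psi$ therefore satisfies $d:=|y_0|\ge\frac34$, with $d=\infty$ for a similarity. For $|y|\le\frac12$ we have $|D\Psi(0)^{-1}D\Psi(y)-I|\le C|y|/d$. Since $DF=D\Psi(G)DG$, it follows that
\begin{equation}\label{eq:omega-step}
 \omega(0,\theta)\le C\theta/d+C\theta^{-3/4}\eps\qquad(0<\theta\le\tfrac14).
\end{equation}

We claim that $1/d\le C(\omega(0,1)+\eps)$. We may assume that $d<\infty$ and that $\omega(0,1)$ is small. Let $R$ be almost optimal for $\omega(0,1)$. By Chebyshev's inequality, there are points $y_\pm\in B_{1/16}(\pm y_0/(4d))$ at which
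\[
 |R^{-1}DF-I|+|DG-I|\le C(\omega(0,1)+\eps).
\]
The ratio $|D\Psi(G(y_+))|/|D\Psi(G(y_-))|$ is then at most $1+C(\omega(0,1)+\eps)$. On the other hand, this ratio equals $|G(y_-)-y_0|^2/|G(y_+)-y_0|^2$, which is at least $1+c/d$. The claim follows.

Fix a sufficiently small $\theta$ in \eqref{eq:omega-step}. After rescaling, we obtain
\[
 \omega(x,\theta r)\le\tfrac12\min\{1,\omega(x,r)\}+C\eps
 \qquad\text{whenever }B_{\Lambda r}(x)\subset\Omega.
\]
Iterating $k$ times, with $2^{-k}\le\eps$, gives \eqref{eq:omega}.
\end{proof}

Call a cube with center $x$ and side $\ell$ \emph{small} if $B_{10\ell}(x)\subset\Omega$ and \eqref{eq:omega} holds for every ball contained in $B_{10\ell}(x)$. Every point of $\Omega$ is the center of a small cube, and dyadic subcubes of small cubes are small. Write $a(Q):=\fint_Q|DF|$. By \eqref{eq:omega},
\begin{equation}\label{eq:child}
 a(Q')\le(1+C\eps)\,a(Q)
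\end{equation}
whenever $Q'$ is a dyadic child of a small cube $Q$.

\subsection{One step of the iteration}

\begin{proposition}[Decay of measure]\label{prop:step}
Let $0<\gamma<2$. For every sufficiently large $L$ there is $\eps_1(\gamma,L)>0$ with the following property. Suppose that $\eps\le\eps_1$, that $Q$ is small, and that $Q_i\subset Q$ are disjoint cubes with $a(Q_i)>(1+\eps L/3)\,a(Q)$. Then
\[
 \sum_i|Q_i|\le e^{-\gamma L}|Q|.
\]
\end{proposition}

\begin{proof}
Rescale so that $Q$ has center $0$ and side $\frac1{10}$. After composing $F$ with a similarity, we can write
\[
 F=\id+\tfrac\eps3v,\qquad\|Dv\|_{L^4(B_1)}\le C.
\]
We first show that, almost everywhere,
\begin{equation}\label{eq:linearized}
 |\Sv v|\le1+C\eps|Dv|^2,\qquad
 |DF|\le1+\tfrac\eps3\bigl(g+1+C\eps|Dv|^2\bigr).
\end{equation}
Let $y_1\ge y_2\ge y_3$ be the eigenvalues of $\Sv v$. Where $\eps|Dv|\le1$,
\[
 \log\lambda_i=\tfrac\eps3(g+y_i)+O(\eps^2|Dv|^2).
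\]
The two inequalities in \eqref{eq:dilatations} then bound $y_1$ and $-y_3$, respectively, by $1+C\eps|Dv|^2$. Where $\eps|Dv|>1$, the first bound in \eqref{eq:linearized} is trivial. The second follows from the first, because $|I+B|\le1+\max_{|e|=1}e\cdot Be+\frac12|B|^2$ for every matrix $B$.

We remove the error in the first bound by mollifying at a variable scale, in the spirit of \cite{Muller}. Let $\mathcal U$ be the open set where the uncentered maximal function of $|Dv|^2\mathbf 1_{B_1}$ exceeds $\eps^{-1/2}$. Then $|\mathcal U|\le C\eps^{1/2}$. For $0<\delta<\frac12$, put
\[
 \rho(x):=\delta\dist(x,\R^3\setminus\mathcal U),\qquad
 \tilde v(x):=\fint_{B_1}v(x+\rho(x)y)\dd y\qquad(x\in B_{3/4}).
\]
This is well defined because $\rho\le C\eps^{1/6}$. The maps $x\mapsto x+\rho(x)y$ are uniformly bi-Lipschitz. Hence $\|D\tilde v\|_{L^2(B_{3/4})}\le C$ and
\begin{equation}\label{eq:Dtilde}
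 D\tilde v(x)=\fint_{B_1}Dv(x+\rho(x)y)\bigl(I+y\otimes\nabla\rho(x)\bigr)\dd y.
\end{equation}
Almost everywhere outside $\mathcal U$ we have $D\tilde v=Dv$, and so $|\Sv\tilde v|\le1+C\eps^{1/2}$ there. In particular,
\begin{equation}\label{eq:close}
 \|D\tilde v-Dv\|_{L^1(B_{3/4})}\le C|\mathcal U|^{1/2}\le C\eps^{1/4}.
\end{equation}

Let $x\in\mathcal U\cap B_{3/4}$ and $B=B_{\rho(x)}(x)$. The concentric ball of radius $2\rho(x)/\delta$ meets the complement of $\mathcal U$. Therefore
\[
 \fint_B|Dv|^2\le8\delta^{-3}\eps^{-1/2}.
\]
If $\eps$ is small in terms of $\delta$, this gives $\fint_B|DF|\le2$. Applying \eqref{eq:omega} on $B$, we then get $\fint_B|Dv-(Dv)_B|\le C$. Since $y$ has mean zero, \eqref{eq:Dtilde} shows that $|D\tilde v(x)-(Dv)_B|\le C\delta$. By \eqref{eq:linearized},
\[
 |\Sv\tilde v(x)|\le1+C\delta^{-3}\eps^{1/2}+C\delta.
\]
Thus $|\Sv\tilde v|\le1+C\delta$ a.e.\ in $B_{3/4}$, once $\eps$ is small in terms of $\delta$.

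Fix $\gamma'\in(\gamma,2)$, and then fix $\delta$ with $\gamma'(1+C\delta)<2$. Let $\tilde g=\frac13\dv\tilde v$. Since $Q\subset B_{3/8}$, Lemma~\ref{lem:local}, rescaled to $B_{3/4}$, gives
\[
 \int_Qe^{\gamma'\tilde g}\dd x\le C(\gamma').
\]
By \eqref{eq:linearized} and \eqref{eq:close}, $|DF|\le1+\frac\eps3(\tilde g+1+b)$ on $Q$, where $b\ge0$ and $\|b\|_{L^1(Q)}\le C\eps^{1/4}$. Also $a(Q)\ge1-C\eps$. If $\eps L\le1$, each $Q_i$ consequently satisfies
\[
 \fint_{Q_i}b>1\qquad\text{or}\qquad\fint_{Q_i}\tilde g>L-C.
\]
Using Jensen's inequality in the second case and summing over $i$, we obtain
\[
 \sum_i|Q_i|\le C\eps^{1/4}+C(\gamma')e^{-\gamma'L}.
\]
It remains to choose $L$ large and then $\eps$ small.
\end{proof}

\subsection{The limiting exponent}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Let $\gamma$, $L$ and $\eps\le\eps_1$ be as in Proposition~\ref{prop:step}. We use the stopping-time argument familiar from the John--Nirenberg lemma.

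In a small cube $Q$, select the maximal dyadic subcubes $Q_i$ with $a(Q_i)>(1+\eps L/3)\,a(Q)$. Their total measure is at most $e^{-\gamma L}|Q|$. Put $A:=e^{\eps(L/3+C)}$. By maximality and \eqref{eq:child}, $a(Q_i)\le A\,a(Q)$. Outside these cubes, $|DF|\le A\,a(Q)$ a.e. Repeating the selection in each $Q_i$, we find
\[
 \bigl|Q\cap\{|DF|>A^ka(Q)\}\bigr|\le e^{-k\gamma L}|Q|\qquad(k\ge1).
\]
Thus $DF\in L^p(Q)$ whenever $p\eps(L/3+C)<\gamma L$. Since $\eps=\log K$, this proves that
\[
 \liminf_{K\downarrow1}p(3,K)\log K\ge\frac{3\gamma L}{L+3C}.
\]
Let $L\to\infty$ and then $\gamma\uparrow2$. The opposite inequality is \eqref{eq:upper}, because $p_*(3,K)\log K\to6$.
\end{proof}

\section{Flows and the remaining problem}\label{sec:consequences}

Let $(v_\tau)_{0\le\tau\le1}$ be a smooth family of vector fields on $\T^3$, and let $F$ be its time-one map. The standard bound for the dilatations of $F$ \cite{Reimann} is
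\begin{equation}\label{eq:flow-K}
 K:=\exp\Bigl(3\int_0^1\kappa(\tau)\dd\tau\Bigr),\qquad\kappa(\tau):=\|\Sv v_\tau\|_\infty.
\end{equation}
As in the planar argument of Gehring and Reich \cite{GR}, the infinitesimal estimate can be integrated along the flow.

\begin{proposition}[Volume distortion under flows]\label{prop:flows}
With $K$ as in \eqref{eq:flow-K}, every Borel set $E\subset\T^3$ satisfies
\[
 |F(E)|\le6e\,|E|^{K^{-1/2}}.
\]
\end{proposition}

\begin{proof}
We may assume that $|E|>0$. Let $V(\tau)$ be the volume of the image $E_\tau$ of $E$ at time $\tau$. Theorem~\ref{thm:fields} gives
\[
 V'=\int_{E_\tau}\dv v_\tau\dd x
 \le3\kappa\int_0^\infty\min\{V,6e^{-2\lambda}\}\dd\lambda
 =\tfrac32\kappa V\log\frac{6e}V.
\]
The function $\ell=\log(6e/V)$ therefore satisfies $\ell'\ge-\frac32\kappa\ell$. Hence $\ell(1)\ge K^{-1/2}\ell(0)$, which implies the assertion.
\end{proof}

For $K>1$, this is a weak $L^{p_*(3,K)/3}$ bound for $\det DF$, and so it is Gehring's exponent. It does not settle the conjecture, because \eqref{eq:flow-K} may exceed the actual dilatation of $F$.

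\begin{remark}[Where symmetry is used]
The obvious extension of $\D(M-I)$ to nonsymmetric $3\times3$ matrices is $\mathbf 1_{\{\lambda_2>1\}}\prod_i(\lambda_i-1)$, with singular values in place of eigenvalues. Along the rank-one line $\operatorname{diag}(2,2,\frac12)+\tau\,e_1\otimes e_2$ it equals $\frac12(\sqrt{16+\tau^2}-5)$ for small $\tau$, which is strictly convex. The extension is thus not quasiconcave, and the proof of Theorem~\ref{thm:gradient} does not transfer to general maps. Section~\ref{sec:fields} avoids this difficulty by duality, but only for the linearized problem. Its pointwise step, Lemma~\ref{lem:pointwise}, is three-dimensional, and we make no claim about the limit in Theorem~\ref{thm:limit} for $n\ge4$.
\end{remark}

\end{document}
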